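\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\debar}{\bar{\partial}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\Proj}{\mathscr{P}}
\newcommand{\hol}{\mathscr{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\RR}{\mathcal{R}}

\title[Optimal regularity for the $\debar$-equation]{Optimal regularity for the
$\debar$-equation with smooth data on a reduced complex space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
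We prove that a smooth $\debar$-closed $(p,q)$-form, $q\geq1$, on any reduced analytic
subset of a pseudoconvex domain has a $\debar$-potential that is $C^1$ across the singular
locus. On relatively compact subdomains we obtain homotopy operators with values in
$C^{1,\theta}$, and a H\"older extension operator that commutes with $\debar$. The
regularity is optimal: for each bidegree and each $\theta>0$ there is a hypersurface on
which $C^{1,\theta}$-potentials need not exist.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a reduced analytic subset of a pseudoconvex domain $D\subset\C^N$ and let
$i\colon X_{reg}\to D$ be the inclusion. We write $\E^{p,q}(X)$ for the Fr\'echet space
$\E^{p,q}(D)/\ker i^*$ of smooth $(p,q)$-forms on $X$. A smooth $\debar$-closed form on $X$
need not have a smooth potential, even locally, see \cite[Example~1.1]{AS}.
Potentials on $X_{reg}$ were found by Henkin and Polyakov \cite{HePo} on complete
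intersections, and by Andersson and Samuelsson \cite{AS} for $(0,q)$-forms on any $X$ of
pure dimension. Samuelsson Kalm \cite[Theorem~1.1]{SK} treated all bidegrees, and
non-reduced spaces are dealt with in \cite{AL,ALLS}. In these general results the potential
is a current whose size at $X_{sing}$ is controlled at best by a negative power of the
distance.

Our main result says that the potential can be chosen continuously differentiable in
ambient space, whatever the singularities are.

\begin{theorem}\label{main}
Let $X$ be a reduced analytic subset of a pseudoconvex domain $D\subset\C^N$, let
$D'\Subset D$, and put $X'=X\cap D'$. There are $\theta>0$ and continuous linear operators
\[
\K\colon\E^{p,q}(X)\to C^{1,\theta}_{p,q-1}(D'),\qquad
\Proj\colon\E^{p,0}(X)\to\Omega^p(D'),
\]
where $\Omega^p$ denotes holomorphic $p$-forms, such that $i^*\K\varphi$ is smooth and,
after pullback to $X'_{reg}$,
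\begin{align*}
\varphi&=\K(\debar\varphi)+\Proj\varphi, && \varphi\in\E^{p,0}(X),\\
\varphi&=\debar\K\varphi+\K(\debar\varphi), && \varphi\in\E^{p,q}(X),\ q\geq1.
\end{align*}
\end{theorem}

We do not assume that $X$ has pure dimension. If it has, then by Stokes' theorem the
formulas also hold as currents on $X'$, as in \cite{SK}. Theorem~\ref{main} is deduced from
the following extension theorem.

\begin{theorem}\label{extension}
With $X$, $D$, and $D'$ as above, there are $\theta>0$ and continuous linear operators
$F\colon\E^{p,q}(X)\to C^{\theta}_{p,q}(D')$, $q\geq0$, such that $i^*F\varphi=\varphi$ on
$X'_{reg}$ and $\debar F\varphi=F\debar\varphi$ as currents in $D'$.
\end{theorem}

To solve a single equation one does not have to shrink the domain.

\begin{theorem}\label{global}
Let $X$ be a reduced analytic subset of a pseudoconvex domain $D\subset\C^N$. If
$\varphi\in\E^{p,q}(X)$ is $\debar$-closed and $q\geq1$, then there is a $(p,q-1)$-form $u$
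of class $C^1$ in $D$ such that $i^*u$ is smooth and $\debar i^*u=\varphi$.
\end{theorem}

No better H\"older class works for all $X$, in any bidegree. In particular $\theta$ in
Theorems~\ref{main} and~\ref{extension} has to depend on $X$.

\begin{theorem}\label{sharp}
Let $0\leq p\leq n$, $1\leq q\leq n$, and $0<\theta\leq1$. There are an algebraic
hypersurface $X\subset\C^{n+1}$ through $0$ and a $\debar$-closed $\varphi\in\E^{p,q}(X)$
such that no form $u$ of class $C^{1,\theta}$ near $0\in\C^{n+1}$ satisfies
$\debar i^*u=\varphi$. If $q\geq2$, then $X$ can be chosen normal.
\end{theorem}

Bounded or H\"older continuous potentials were known for special singularities. Ruppenthal
and Zeron \cite{RZ} treat compactly supported forms on weighted homogeneous varieties.
L\"ark\"ang and Ruppenthal \cite{LR} show that the operators of \cite{AS} give
$C^\alpha$-potentials, $\alpha<1$, on cones over smooth complete intersections of low
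degree, and \cite{ALRSW} gives H\"older potentials at du~Val singularities. These results
allow non-smooth data, which ours do not. For smooth data on a general $X$ we know of no
earlier result giving even bounded potentials. Our operators are less explicit than the
integral operators in \cite{AS,SK}. We make no claim about the regularity of the latter,
and we do not construct a fine resolution by $C^1$-forms.

The idea of the proof is as follows. We write a form as $\Psi(z,w)$, almost holomorphic in
$z$ and almost antiholomorphic in $w$, and then move only $w$ by a homotopy $h_t$. There is
in general no Lipschitz retraction onto $X$. There is, however, a Lipschitz homotopy of the
identity such that $h_t$ maps the $t^M$-neighborhood of $X$ into $X$. We construct it in
Section~\ref{collapsesec}, building on Valette's Lipschitz contraction to a point
\cite{V2}. The errors that arise are $O(t^\infty)$ on $X$, and they are absorbed by means of
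the structure form of \cite{AS,SK}.

\section{Preliminaries}\label{prelim}

We fix $p$ and assume, as we may, that $X\neq D$. A $(p,q)$-form in $D$ is regarded as a
$(0,q)$-form with values in the trivial bundle $E_0=\Lambda^{p,0}T^*D$. The operator
$\debar^\beta=\partial^{|\beta|}/\partial\bar z^\beta$ acts on the coefficients.

\subsection{Smooth forms modulo a coherent sheaf}
Let $\J^p\subset\Omega^p$ be the coherent sheaf of holomorphic $p$-forms whose pullback to
$X_{reg}$ vanishes. Put
\[
\E^q=\E^{p,q}(D),\quad \N^q=\E^q\cap\ker i^*,\quad
\I^q=\Gamma(D,\J^p\E^{0,q}),\quad \Q^q=\E^q/\I^q .
\]
Then $\I^q\subset\N^q$, so $i^*$ is defined on $\Q^q$. The class of $\psi$ in $\Q^q$ is
denoted by $[\psi]$. We use two theorems of Malgrange \cite[Chapter~VI]{Mal}: the sheaf of
smooth functions is flat over $\hol$, and a submodule of smooth sections that is locally
generated by finitely many analytic sections is closed. Thus $\I^q$ and $\Q^q$ are
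Fr\'echet spaces and $\J^p\E^{0,\bullet}$ is a fine resolution of $\J^p$. By Cartan's
Theorem~B,
\begin{equation}\label{exact}
(\I^\bullet,\debar)\ \text{is exact in positive degrees.}
\end{equation}

\subsection{Negligible families}
A family $\alpha_t$ in a Fr\'echet space, defined for almost all $t\in(0,1]$, is
\emph{moderate} if each continuous seminorm of $\alpha_t$ is $O(t^{-C})$ for some $C$. It is
\emph{negligible} if each such seminorm is $O(t^\infty)$, i.e., $O(t^k)$ for all $k$.

\begin{lemma}\label{negl}
Let $\alpha_t$ be a moderate family in $\E^0$. Assume that
$|i^*\debar^\beta\alpha_t|=O(t^\infty)$ for each $\beta$, uniformly on $X_{reg}\cap L$ for
each compact $L\subset D$. Then $[\alpha_t]$ is negligible in $\Q^0$.
\end{lemma}

\begin{proof}
We use the division formula for smooth functions from \cite{A,AW}. By a partition of unity
we may assume that $D$ is a small ball and that the $\alpha_t$ are supported in a compact
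subset of a smaller ball $D'$.

Suppose first that $X$ has pure dimension $n\geq\max(p,1)$. Choose a free resolution of
$\Omega^p/\J^p$ whose first map is $f_1\colon E_1\to E_0$. We need the following facts from
\cite[Proposition~3.3 and Section~5]{SK}. There are smooth forms $U^\epsilon(\zeta)$ and
$R^\epsilon(\zeta)$, converging to currents $U$ and $R$, and holomorphic Hefer forms $H$,
such that $G^\epsilon=HR^\epsilon+f_1(z)HU^\epsilon$ is a weight. This gives, for smooth
sections $a$ of $E_0$,
\begin{equation}\label{rep}
a(z)=\int_\zeta G^\epsilon\wedge g\wedge(a+B\wedge\debar a),\qquad z\in D',
\end{equation}
where $B$ is the full Bochner--Martinelli form and $g$ is a smooth weight with compact
support in $\zeta$. Moreover, $R\wedge d\zeta$ is the direct image of a semi-meromorphic
$(n-p,*)$-current $\tilde\omega$ on a resolution of singularities $\pi\colon\tilde X\to X$.

By the Banach--Steinhaus theorem, $U^\epsilon$, $R^\epsilon$, and $\tilde\omega$ have order
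at most some $l$ near the support of $g$, uniformly in $\epsilon$. Given $m$, let
$k=m+l+2N$. For $\alpha\in\E^0$ and fixed $z$, apply \eqref{rep} to
\[
a(\zeta)=\sum_{|\beta|\leq k}\debar^\beta\alpha(\zeta)\,(\bar z-\bar\zeta)^\beta/\beta! .
\]
Then $a(z)=\alpha(z)$. The sum for $\debar a$ telescopes and leaves only terms with
$|\beta|=k$. Hence
\[
a+B\wedge\debar a=\sum_{|\beta|\leq k+1}\Theta_\beta(\zeta,z)\,\debar^\beta\alpha(\zeta),
\]
with $\Theta_\beta$ of class $C^{m+l}$ and independent of $\alpha$. Letting $\epsilon\to0$
we get $\alpha=f_1c+e$ in $D'$, where $c$ and $e$ are of class $C^m$ and $e$ is the term
containing $R$. The description of $R$ gives a compact $\tilde L\subset\tilde X$ such that
\[
\|e\|_{C^m}\leq C\sum_{|\beta|\leq k+1}\|\pi^*\debar^\beta\alpha\|_{C^l(\tilde L)}.
\]
Since $c$ can be approximated in $C^m$ by smooth sections, the right-hand side also bounds
the quotient $C^m$-seminorm of $[\alpha]$. The families $\pi^*\debar^\beta\alpha_t$ are
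moderate, and they are locally uniformly $O(t^\infty)$. By interpolation between $C^0$ and
$C^{2l}$ they are $O(t^\infty)$ in $C^l(\tilde L)$. This proves the lemma in the present
case.

If $p>n$ then $\Q^0=0$, and if $n=p=0$ the lemma follows from Taylor's formula. In general,
let $X_n$ be the union of the $n$-dimensional components of $X$, with corresponding spaces
$\Q^0_n$. The map $\Q^0\to\bigoplus_n\Q_n^0$ is injective by flatness, and its image is
closed by the second theorem of Malgrange. It is therefore a topological embedding, and the
lemma follows.
\end{proof}

\subsection{Subanalytic sets}
\emph{Definable} means globally subanalytic, and $f\sim g$ means that $f/C\leq g\leq Cf$
for some constant $C$. We need two results of Valette, which go back to \cite{V1}.

\begin{itemize}
\item[(V1)] If $W\subset\R^d$ is definable with empty interior, then some definable
bi-Lipschitz homeomorphism of $\R^d$ maps $W$ into a finite union of graphs of definable
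Lipschitz functions on $\R^{d-1}$. See \cite[Corollary~2.4]{V3} and \cite[Lemma~2.1.5]{V2}.
\item[(V2)] If $f\geq0$ is definable on $\R^d$, then $\R^d$ has a finite definable partition
on each piece of which $f$ is $\sim$ to a product of rational powers of distances to
definable sets. See \cite[Proposition~2.2.1]{V2}.
\end{itemize}

We also use \L ojasiewicz's inequality and the existence of subanalytic triangulations and
Whitney stratifications.

\section{Collapsing a neighborhood of a subanalytic set}\label{collapsesec}

We write $h_t(y)=h(t,y)$, and $d(y,A)$ is the distance from $y$ to $A$.

\begin{proposition}\label{collapse}
Let $A_1,A_2,\ldots$ be a locally finite family of compact subanalytic subsets of an open
set $D\subset\R^d$. There is a locally Lipschitz map $h\colon[0,1]\times D\to D$ with
$h_0=\mathrm{id}$ and the following property. For each $j$ there are $M_j,t_j>0$ such that
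$h_t(y)\in A_j$ whenever $t\leq t_j$ and $d(y,A_j)\leq t^{M_j}$.
\end{proposition}

The main step is the next lemma. The normal form in its proof, and the lifting between
graphs under condition (a), follow \cite[Lemma~2.2.3 and Theorem~2.3.1]{V2}. What we add is
the compression in the fibers, which gives (b).

\begin{lemma}\label{squeeze}
Let $\F$ be a finite set of non-negative definable functions on $\R^d$ that are bounded on
bounded sets, and let $L\subset\R^d$ be bounded. There are $C,M,\gamma,t_0>0$ and
$C$-Lipschitz maps $h^\lambda\colon[0,t_0]\times L\to\R^d$, $0<\lambda\leq1$, with
$h_0^\lambda=\mathrm{id}$, such that for all $f\in\F$ and $v\in L$,
\begin{itemize}
\item[(a)] $f(h^\lambda_t v)\leq Cf(v)$,
\item[(b)] $f(h^\lambda_t v)\leq C\lambda^\gamma f(v)$ if $f(v)\leq t^M$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $d$. If $d=0$, take $t_0$ so small that $f\leq t_0^M$ implies $f=0$. Let
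$d\geq1$ and write $v=(x,y)\in\R^{d-1}\times\R$.

\smallskip
\emph{Step 1: a normal form.} By (V2) there is a finite definable partition such that, on
each piece, each $f\in\F$ either vanishes identically or is $\sim$ to a product of powers
of non-vanishing functions $d(\cdot,W_j)$. Replacing the $W_j$ by their boundaries, we may
assume that they have empty interior. The lemma is invariant under definable bi-Lipschitz
homeomorphisms. By (V1) we may thus assume that the $W_j$ and the boundaries of the pieces
lie in the graphs of finitely many definable Lipschitz functions $\xi_k(x)$.

Put $c_{jk}(x)=d((x,\xi_k(x)),W_j)$. If $k$ minimizes $|y-\xi_k(x)|$, then
$d(v,W_j)\gtrsim|y-\xi_k(x)|$ because the graphs are Lipschitz. The triangle inequality then
gives
\begin{equation}\label{dist}
d(v,W_j)\sim\max\big(|y-\xi_k(x)|,\,c_{jk}(x)\big).
\end{equation}
Choose a ball $L'$ and a number $y_0$ with $L\subset L'\times[-y_0,y_0]$. Rearrange the
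functions $\xi_k$, $(\xi_k+\xi_l)/2$, $\xi_k\pm c_{jk}$, and $\pm y_0$ pointwise as Lipschitz
functions $\zeta_0\leq\cdots\leq\zeta_m$, and put $\eta_k=\zeta_{k+1}-\zeta_k$. Partition
$\R^{d-1}$ into finitely many definable sets $\Sigma$ such that the differences of all these
functions have constant sign on each $\Sigma$, and such that each band
$\{x\in\Sigma,\ \zeta_k(x)<y<\zeta_{k+1}(x)\}$ lies in one piece of the first partition. By
\eqref{dist}, on each non-empty band we have $f\sim b(x)|y-\xi(x)|^r$, where $b\geq0$ is
definable, $r\in\mathbb Q$, and $\xi\leq\zeta_k$ or $\xi\geq\zeta_{k+1}$ on $\Sigma$.

On the lower half of the band write $y=\zeta_k+\nu\eta_k$ with $0<\nu\leq1/2$. Then
$|y-\xi|\sim\max(a,\nu\eta_k)$, where $a=|\zeta_k-\xi|$. It follows that
\begin{equation}\label{normal}
\text{(I)}\ \ f\sim\max\big(A(x),B(x)\nu^{r}\big)\qquad\text{or}\qquad
\text{(II)}\ \ f\sim\min\big(A(x),B(x)\nu^{-r}\big),
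\end{equation}
where now $r>0$ and $A,B\geq0$ are definable. (If $f\sim b$, use (I) with $B=0$.) We may
assume that $A$ and $B$ are bounded on bounded sets. In case (I) this holds because $f$ is.
In case (II), letting $\nu\to0$ shows it for $A$, and $B$ can be replaced by $\min(A,B)$.
The upper halves are treated in the same way, with $1-\nu$ in place of $\nu$.

\smallskip
\emph{Step 2: the maps.} Apply the induction hypothesis to $L'$ and the following
functions: the characteristic functions of the sets $\Sigma$, the $\eta_k$, the
$f(x,\zeta_k(x))$, and all $A$ and $B$ from \eqref{normal}, extended by zero. Let $M$ and
$\gamma$ be the resulting constants, and let $x'$ be the image of $x$ under the resulting
map with parameters $t$ and $\lambda$. By (a), $x$ and $x'$ lie in the same set $\Sigma$.

Choose $\kappa>0$ and $K\geq1$ such that $\kappa r\leq\gamma/2$ and $Kr\geq M$ for all $r$
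in \eqref{normal}, and put $\mu=\lambda^\kappa$. For $t\leq1/4$ define
\[
\phi(\nu)=\mu\nu+(1-\mu)\min\big(\nu,2(\nu-t^K)_+\big),\quad 0\leq\nu\leq\tfrac12,
\qquad \phi(1-\nu)=1-\phi(\nu).
\]
This function is Lipschitz in $(t,\nu)$, uniformly in $\lambda$, and it is the identity for
$t=0$. On $[0,1/2]$ we have $\mu\nu\leq\phi(\nu)\leq\nu$. The first inequality is an
equality for $\nu\leq t^K$, and the second for $\nu\geq2t^K$. Set
\[
h^\lambda_t\big(x,\zeta_k(x)+\nu\eta_k(x)\big)=\big(x',\zeta_k(x')+\phi(\nu)\eta_k(x')\big),
\qquad 0\leq\nu\leq1 .
\]
The last coordinate equals $\zeta_0(x')+\sum_k\phi(\nu_k(v))\eta_k(x')$. Here
$\nu_k=\min((y-\zeta_k)_+,\eta_k)/\eta_k$, and a term is $0$ if $\eta_k(x)=0$. If
$\eta_k(x_1)$ and $\eta_k(x_2)$ are positive, then
\[
|\nu_k(v_1)-\nu_k(v_2)|\leq C|v_1-v_2|/\eta_k(x_1),\qquad \eta_k(x_1')\leq C\eta_k(x_1).
\]
Moreover $\eta_k(x')$ is Lipschitz in $(t,x)$, which also takes care of the case where one
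of the two widths vanishes. Hence each term, and so $h^\lambda$, is Lipschitz uniformly in
$\lambda$.

\smallskip
\emph{Step 3: the estimates.} We prove (a) and (b) with $M'=M+1+K\max r$ in place of $M$,
with a smaller $\gamma$, and for small $t$. On the graphs of the $\zeta_k$ they hold by
induction. The map $h_t^\lambda$ preserves each half band, so we can use \eqref{normal}.
Write $A',B',\nu'$ for $A(x'),B(x'),\phi(\nu)$.

In case (I), (a) is clear since $\nu'\leq\nu$. If $f(v)\leq t^{M'}$, then $A\leq t^M$, so
$A'\leq C\lambda^\gamma A$. Moreover, either $B\leq t^M$, so that $B'\leq C\lambda^\gamma B$,
or $\nu\leq t^K$, so that $\nu'=\lambda^\kappa\nu$. This gives (b).

In case (II) there are three possibilities. If $B\leq t^M$, then
\begin{equation}\label{gain}
B'(\nu')^{-r}\leq C\lambda^{\gamma}\mu^{-r}B\nu^{-r}\leq C\lambda^{\gamma/2}B\nu^{-r}.
\end{equation}
If $\nu\geq2t^K$, then $\nu'=\nu$. In the remaining case
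$B\nu^{-r}\geq 2^{-r}t^{M-Kr}\gtrsim1\gtrsim A$, so that $f(v)\sim A$, while
$f(h_t^\lambda v)\lesssim A'\lesssim A$. Thus (a) holds in all three cases. Finally, let
$f(v)\leq t^{M'}$. If the minimum in (II) is $A$, then $A\leq t^M$ and (b) follows from
$A'\leq C\lambda^\gamma A$. Otherwise $B\leq t^M$, and (b) follows from \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{collapse}]
Choose a locally finite family of compact neighborhoods $L_j\subset D$ of the $A_j$. Apply
Lemma~\ref{squeeze} on $L_j$ to the functions $d(\cdot,A_k)$ with
$A_k\cap L_j\neq\emptyset$, and let $\lambda\to0$ along a suitable sequence. By the
Arzel\`a--Ascoli theorem we get a Lipschitz homotopy $h^j$ of the identity. It increases
each of these distances by at most a constant factor, and for some $M$ it satisfies
$h_t^j(y)\in A_j$ if $d(y,A_j)\leq t^M$.

Let $\chi_j$ be a cut-off function supported in the interior of $L_j$ and equal to $1$ near
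$A_j$. Put $g^j_t(y)=h^j(c_j\chi_j(y)t,y)$ on $L_j$ and $g_t^j(y)=y$ elsewhere. We take
$c_j>0$ so small that $|g_t^j(y)-y|\leq2^{-j-2}\min(1,d(y,\partial D))$. For every $k$ we
then have $d(g_t^jy,A_k)\leq C_{jk}d(y,A_k)$. The successive images of a compact set under
$g_t^1,g_t^2,\ldots$ stay in a compact subset of $D$. Hence
$h_t=\lim_jg_t^j\circ\cdots\circ g_t^1$ is locally a finite composition, and so it is
locally Lipschitz in $(t,y)$.

If $t$ is small and $d(y,A_j)\leq t^{M+1}$, then the first $j-1$ maps keep $y$ within
distance $(c_jt)^M$ of $A_j$. The next one sends it into $A_j$, and the later ones preserve
$A_j$.
\end{proof}

\section{A homotopy formula in ambient space}\label{homotopysec}

\subsection{Separating $z$ from $\bar z$}
We use almost analytic extensions, in the following linear form.

\begin{lemma}\label{almost}
There is a continuous linear map $f\mapsto\tilde f$ from $C^\infty(D)$ to
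$C^\infty(D\times D)$ such that, if $f$ has Taylor series
$\sum c_{\alpha\beta}(z-x)^\alpha(\bar z-\bar x)^\beta$ at $x$, then $\tilde f(z,w)$ has
Taylor series $\sum c_{\alpha\beta}(z-x)^\alpha(\bar w-\bar x)^\beta$ at $(x,x)$.
\end{lemma}

\begin{proof}
Borel's theorem, applied on the Fourier transform side, gives a Schwartz function $\mu$ on
$\C$ such that $\int Q(\lambda,\bar\lambda)\mu\,dV=Q(1,0)$ for all polynomials $Q$. Let
$\chi_j$ be a locally finite partition of unity with compact supports, and let
$\chi_j'\in C_c^\infty(D)$ equal $1$ near $\operatorname{supp}\chi_j$. Then
\[
\tilde f(z,w)=\sum_j\chi_j(w)\int_\C(\chi_j'f)\big(w+\lambda(z-w)\big)\mu(\lambda)\,dV(\lambda)
\]
has the required properties.
\end{proof}

To $\psi=\sum_J\psi_Jd\bar z_J\in\E^q$ we associate the $E_0$-valued form
$\Psi=\sum_J\tilde\psi_J(z,w)\,d\bar w_J$ on $D\times D$. If $\Psi'$ is associated to
$\debar\psi$, then
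\begin{equation}\label{dPsi}
d\Psi=\partial_z\Psi+\Psi'+\Xi,
\end{equation}
where $\Xi$ vanishes to infinite order on the diagonal. So do the derivatives
$\partial\Psi/\partial\bar z_j$.

Fix a locally finite subanalytic triangulation of $X$ compatible with $X_{sing}$. From now
on $\sigma$ denotes an open simplex that is open in $X$. These simplices lie in $X_{reg}$
and their union is dense in $X$. By a \emph{tangent space of $\sigma$ at
$w\in\bar\sigma$} we mean a limit of spaces $T_{w'}X$ with $\sigma\ni w'\to w$. We write
$\Psi(z,w)(\xi;\eta)$ for the value of $\Psi$ when its $E_0$-part is evaluated on
$\xi=(\xi_1,\ldots,\xi_p)$ and its $d\bar w$-part on $\eta=(\eta_1,\ldots,\eta_q)$.

\begin{lemma}\label{flat}
Let $\psi\in\N^q$. For each $\sigma$ and $k$ there is a constant $C$ such that
\[
|\Psi(z,w)(\xi;\eta)|\leq C|z-w|^k
\]
whenever $z\in\sigma$, $w\in\bar\sigma$, the $\xi_j$ are unit vectors in $T_zX$, and the
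$\eta_j$ are unit vectors in one tangent space of $\sigma$ at $w$.
\end{lemma}

\begin{proof}
Resolving the closure of the graph of the Gauss map, we get a resolution
$\pi\colon\tilde X\to X$, biholomorphic over $X_{reg}$, on which $TX_{reg}$ extends to a
holomorphic subbundle $\mathcal T$ of $\tilde X\times\C^N$. For $a,b\in\tilde X$ let
$G(a,b)$ be the restriction of $\Psi(\pi a,\pi b)$ to $\xi_j\in\mathcal T_a$ and
$\eta_j\in\mathcal T_b$. This is a smooth section of a vector bundle on
$\tilde X\times\tilde X$. Let $S$ be the closure of $\pi^{-1}\sigma$ and put
$Z=\{(a,b)\in S\times S:\pi a=\pi b\}$. By \L ojasiewicz's inequality,
$d((a,b),Z)\leq C|\pi a-\pi b|^\epsilon$ on $S\times S$ for some $\epsilon>0$. It is
therefore enough to show that $G$ vanishes to infinite order at each $(a,b)\in Z$.

Let $x=\pi a=\pi b$. Since $\sigma$ is a simplex, $x$ has arbitrarily small neighborhoods
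that meet $\sigma$ in connected sets. Hence $\pi$ maps the germs $(\tilde X,a)$ and
$(\tilde X,b)$ into the same irreducible component $Y$ of the germ $(X,x)$. Let $n=\dim Y$.
A formal holomorphic $q$-form $\gamma$ at $x$ induces formal sections $\gamma_a$ and
$\gamma_b$ of $\Lambda^q\mathcal T^*$ at $a$ and $b$. We claim that
\begin{equation}\label{ab}
\gamma_a=0\iff\gamma_b=0 .
\end{equation}

The completed local ring $\hat\hol_Y$ is an integral domain, and it is finite over
$\C[[z']]$ for suitable coordinates $z'=(z_1,\ldots,z_n)$. Each of its non-zero ideals thus
contains a non-zero element of $\C[[z']]$. Pullback to $a$ is injective on $\C[[z']]$,
because the Jacobian of $z'\circ\pi$ does not vanish identically (differentiate a relation
of least order). So $\hat\hol_Y\to\hat\hol_{\tilde X,a}$ is injective. Now choose
holomorphic vector fields $v_1,\ldots,v_n$ near $x$ that are tangent to $Y$ and generically
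span its tangent spaces. Generically near $a$ they give a frame for $\mathcal T$. Hence
$\gamma_a=0$ if and only if all $\gamma(v_{j_1},\ldots,v_{j_q})$ vanish in $\hat\hol_Y$.
The same is true for $b$, and \eqref{ab} follows.

By Lemma~\ref{almost}, in holomorphic frames the Taylor series of $G$ at $(a,b)$ is
holomorphic in the first variable and antiholomorphic in the second. It is obtained from
the Taylor series of $\psi$ at $x$ by pulling back the holomorphic part to $a$ and the
antiholomorphic part to $b$. The coefficient of each monomial in the first variable is thus
the conjugate of $\gamma_b$, for a formal $q$-form $\gamma$ that does not depend on $b$.
For $b=a$ the whole series vanishes, since on the diagonal it is the Taylor series of
$\psi|_{\mathcal T}=0$. So $\gamma_a=0$ for all these $\gamma$, and \eqref{ab} concludes
the proof.
\end{proof}

\subsection{The homotopy operator}

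\begin{proposition}\label{key}
There is a linear map $T$ from $\E^q$ to continuous $(p,q-1)$-forms in $D$, and there are
continuous linear maps $\Lambda\colon\E^q\to\E^q$ and $\tau\colon\N^q\to\Q^{q-1}$, where
$T=\tau=0$ if $q=0$, such that the following holds.
\begin{itemize}
\item[(i)] For each $D'\Subset D$ there is $\theta>0$ such that
$T\colon\E^q\to C^\theta_{p,q-1}(D')$ is continuous.
\item[(ii)] $\psi=\debar T\psi+T\debar\psi+\Lambda\psi$ as currents in $D$.
\item[(iii)] If $\psi\in\N^q$, then $i^*T\psi=i^*\tau\psi$ and
$\debar\tau\psi+\tau\debar\psi+[\Lambda\psi]=0$ in $\Q^q$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{collapse} to the sets $\bar\sigma$, and let $h$ and $M_\sigma$ be the
resulting map and exponents. Choose smooth functions $K\geq2$ and $c$ in $D$ such that
$K>M_\sigma$ on $\bar\sigma$ and $0<c(z)<\min(1,d(z,\partial D))$. Put
$\delta(t,z)=c(z)t^{K(z)}$. For $a$ in the unit ball of $\C^N$, the map
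\[
\Gamma_a\colon[0,1]\times D\to D\times D,\qquad
\Gamma_a(t,z)=\big(z,h(t,z+\delta(t,z)a)\big),
\]
is locally Lipschitz, uniformly in $a$, and $\Gamma_a(0,z)=(z,z)$. Let $\rho$ be a test
function in the unit ball with integral $1$. For a form on $[0,1]\times D$, let $\{\cdot\}$
denote the part that contains neither $dt$ nor any $dz_j$; the values in $E_0$ are not
affected. With $\Psi$ and $\Xi$ as in \eqref{dPsi}, define
\begin{gather*}
\Pi_t\psi=\int\{\Gamma_a^*\Psi\}\rho(a)\,dV(a),\qquad
T_t\psi=\int\{\partial_t\lrcorner\,\Gamma_a^*\Psi\}\rho(a)\,dV(a),\\
V_t\psi=\int\{\partial_t\lrcorner\,\Gamma_a^*\Xi\}\rho(a)\,dV(a).
\end{gather*}
The usual homotopy formula for $d$ holds for Lipschitz maps in the sense of currents, as one
sees by smoothing the maps. We apply it to $\Gamma_a^*\Psi$. Each term of
$\Gamma_a^*\partial_z\Psi$ contains some $dz_j$, so \eqref{dPsi} gives
\begin{equation}\label{hom}
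\Pi_1\psi-\Pi_s\psi=\int_s^1\big(\debar T_t\psi+T_t\debar\psi+V_t\psi\big)\,dt,
\qquad 0\leq s\leq1,
\end{equation}
and $\Pi_0\psi=\psi$.

For $t>0$ we use the chain rule and substitute $y=z+\delta a$. The $E_0$-valued
coefficients of $\Pi_t\psi$ and $T_t\psi$ then become finite sums of integrals
\begin{equation}\label{kernel}
\int k_t(z,y)\,\Psi\big(z,h(t,y)\big)(\,\cdot\,;\eta_1,\ldots,\eta_q)\,dV(y).
\end{equation}
Here the $\eta_j$ are first order partial derivatives of $h$ at $(t,y)$. They are locally
bounded and do not depend on $z$. The kernel $k_t$ is $\delta^{-2N}\rho(a)$ times a
polynomial in $a$, $\bar a$, and the first derivatives of $\delta$, evaluated at
$a=(y-z)/\delta$. It is smooth in $z$ and supported where $|y-z|\leq\delta$. For $z$ in a
compact set $L$ we have
\begin{equation}\label{kest}
\int|\nabla_z^mk_t(z,y)|\,dV(y)\leq C_mt^{-mK'},
\end{equation}
where $K'>1$ depends only on $L$, and $|z-h(t,y)|\leq Ct$ on the support of $k_t$.

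It follows that $\Pi_t\psi$ and $T_t\psi$ are moderate families of smooth forms. The form
$V_t\psi$ is given by similar integrals with $\Xi$ in place of $\Psi$, so it is negligible.
In these estimates the constants are bounded by seminorms of $\psi$. We set
\[
T\psi=-\int_0^1T_t\psi\,dt,\qquad \Lambda\psi=\Pi_1\psi-\int_0^1V_t\psi\,dt .
\]
Then $\Lambda$ is continuous on $\E^q$, and (ii) is \eqref{hom} with $s=0$. By \eqref{kest}
with $m=0$ and $m=1$, for nearby points $z,z'$ in a compact set,
\[
|T\psi(z)-T\psi(z')|\leq C\int_0^1\min\big(1,t^{-K'}|z-z'|\big)\,dt\leq C'|z-z'|^{1/K'}.
\]
This proves (i).

Now let $\psi\in\N^q$. We claim that $[\Pi_t\psi]$ and $[T_t\psi]$ are negligible. By
Lemma~\ref{negl} it is enough to estimate $i^*\debar^\beta$ of \eqref{kernel}, and by
continuity we may take $z$ in one of the simplices $\sigma$. Terms in which a derivative
$\partial/\partial\bar z_j$ falls on $\Psi$ are $O(t^\infty)$, since
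$\partial\Psi/\partial\bar z_j$ vanishes to infinite order on the diagonal. In the remaining
term all derivatives fall on $k_t$.

For small $t$, the support of $k_t(z,\cdot)$ lies in the open set
$\{d(y,\bar\sigma)<t^{M_\sigma}\}$, where $h$ takes values in $\bar\sigma$. Take a Whitney
stratification of $\bar\sigma$ compatible with $\sigma$. Almost every point of this open set
is a point of differentiability of $h$ and a density point of the preimage of a stratum. At
such a point the derivative of $h$ takes values in the tangent space of that stratum. By
Whitney's condition (a), this space is contained in a tangent space of $\sigma$. Thus
Lemma~\ref{flat} applies to the integrand almost everywhere, and by \eqref{kest} the
remaining term is $O(t^\infty)$ too. The claim follows.

We can therefore define $\tau\psi=-\int_0^1[T_t\psi]\,dt$ in $\Q^{q-1}$. It is the pointwise
limit of the continuous maps $\psi\mapsto-\int_s^1[T_t\psi]\,dt$, so it is continuous by the
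Banach--Steinhaus theorem. Clearly $i^*\tau\psi=i^*T\psi$. For $s>0$ all terms in
\eqref{hom} are smooth. Taking classes in $\Q^q$ and letting $s\to0$, we have
$[\Pi_s\psi]\to0$, and we obtain the last identity in (iii).
\end{proof}

\section{The operators $F$, $\K$, and $\Proj$}\label{opsec}

\subsection{Extension}
The topology of $\E^q$ is defined by Hilbert seminorms. By orthogonal projection, every
continuous linear map from a subspace of $\E^q$ to a Banach space therefore extends
continuously to $\E^q$.

\begin{proof}[Proof of Theorem~\ref{extension}]
Let $\theta$ be as in Proposition~\ref{key} (i). For $q\geq0$ let $B^q$ be the Banach space
of $(p,q)$-forms $v$ in $D'$ such that $v$ and $\debar v$ are in $C^\theta(D')$. Let
$B^{-1}$ consist of the holomorphic forms in $B^0$, and let $\debar\colon B^{-1}\to B^0$
mean the inclusion. Regularization shows that $i^*\debar v=\debar i^*v$ for $v\in B^q$,
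$q\geq0$. Hence $B_0^\bullet=B^\bullet\cap\ker i^*$ is a closed subcomplex. We write $1$ for
restriction to $D'$.

We first construct continuous maps $S\colon\E^q\to B_0^{q-1}$, $q\geq0$, such that
\begin{equation}\label{null}
\debar S+S\debar=1\quad\text{on }\I^\bullet .
\end{equation}
Let $Z^q=\I^q\cap\ker\debar$. Define $S$ on $Z^0$ by restriction and extend it to $\E^0$.
Suppose that $S$ is defined on $\E^q$ and that $\debar S=1$ on $Z^q$. Then
$1-\debar S\colon\I^q\to B_0^q$ vanishes on $Z^q$. By \eqref{exact} and the open mapping
theorem it equals $S\debar$ for a continuous map $S\colon Z^{q+1}\to B_0^q$. This map
satisfies $\debar S=1$, and we extend it to $\E^{q+1}$. By induction we get \eqref{null}.

The operator $F_0=1-\debar S-S\debar$ commutes with $\debar$ and vanishes on $\I^\bullet$.
It thus induces a map of complexes $F_0\colon\Q^\bullet\to B^\bullet$, and $i^*F_0=i^*$. On
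$\N^q$ we now put
\[
S'=T-F_0\tau+S\Lambda .
\]
By Proposition~\ref{key}, $S'$ maps $\N^q$ continuously into $B_0^{q-1}$. Since $\Lambda$
commutes with $\debar$ by (ii), we have on $\N^\bullet$ that
\[
\debar S'+S'\debar=(1-\Lambda)-F_0(\debar\tau+\tau\debar)+(1-F_0)\Lambda
=1-F_0\big(\debar\tau+\tau\debar+[\Lambda]\big)=1 .
\]
Extend $S'$ to continuous maps $\E^q\to B_0^{q-1}$ and set $F=1-\debar S'-S'\debar$. Then
$F$ commutes with $\debar$, satisfies $i^*F=i^*$, and vanishes on $\N^\bullet$. It therefore
descends to $\E^{p,\bullet}(X)$.
\end{proof}

\subsection{Smoothing on the regular part}\label{smoothing}
We use a variant of de~Rham's regularization. Let $U\subset D$ be open and put
$Y=X_{reg}\cap U$. Choose coordinate polydiscs $W_j\Subset U\setminus X_{sing}$, in each of
which $X$ is a coordinate subspace, such that the sets $Y_j=X\cap W_j$ form a locally finite
cover of $Y$. Choose $\chi_j\in C_c^\infty(Y_j)$ such that the interiors of the sets
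$\{\chi_j=1\}$ cover $Y$.

In the coordinates on $Y_j$, let $\mathsf E$ be the standard fundamental solution of
$\debar\debar^*+\debar^*\debar$, let $\rho_\epsilon$ be a radial mollifier, and put
$b_\epsilon u=\debar^*\big((\mathsf E-\rho_\epsilon*\mathsf E)*u\big)$. The kernel of
$b_\epsilon$ is smooth off the origin, is supported in the $\epsilon$-ball, and has
$L^1$-norm $O(\epsilon)$. Moreover
$\debar b_\epsilon+b_\epsilon\debar=1-\rho_\epsilon*{}$. For small $\epsilon_j$ let
\[
\A_j=\chi_jb_{\epsilon_j},\qquad
\RR_j=1-\debar\A_j-\A_j\debar
=1-\chi_j(1-\rho_{\epsilon_j}*{})-\debar\chi_j\wedge b_{\epsilon_j}.
\]
The operator $\RR_j$ commutes with $\debar$. The form $\RR_ju$ is smooth in the interior of
$\{\chi_j=1\}$, and also wherever $u$ is smooth. The sums
\begin{equation}\label{sums}
1-\RR=\sum_j(1-\RR_j)\RR_{j-1}\cdots\RR_1,\qquad \A=\sum_j\A_j\RR_{j-1}\cdots\RR_1
\end{equation}
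are locally finite on $Y$, and $1-\RR=\debar\A+\A\debar$. The operator $\RR$ maps continuous
forms to smooth forms and fixes holomorphic $p$-forms, and $\A$ preserves smoothness.

The $j$th terms in \eqref{sums} give forms with compact support in $Y_j$. We extend these to
$U$ by pulling back under the coordinate projection $W_j\to Y_j$ and multiplying by a fixed
cut-off function in the normal variables. Fix $\epsilon_1,\ldots,\epsilon_{j-1}$ and let
$\epsilon_j\to0$. Then the extended $j$th terms, applied to $i^*u$, tend to $0$ in $C^1$ for
each $C^1$-form $u$ in $U$. They also tend to $0$ in norm as operators
$C^{1,\theta}(U)\to C^{1,\theta/2}(U)$. Choosing the $\epsilon_j$ successively, so that
these norms are at most $2^{-j}$, we can achieve either of the following.
\begin{itemize}
\item[(S1)] Given $0<\theta<1$, the maps $u\mapsto\RR i^*u$ and $u\mapsto\A i^*u$ lift to
bounded operators $C^{1,\theta}(U)\to C^{1,\theta/2}(U)$. The lift of the second one depends
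only on $i^*u$.
\item[(S2)] Given two $C^1$-forms $u$ and $v$ in $U$, the forms $\RR i^*u$ and $\A i^*v$ are
pullbacks of $C^1$-forms in $U$.
\end{itemize}

\subsection{Solving the $\debar$-equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a strictly pseudoconvex $D''\Subset D$ containing the holomorphic hull of
$\overline{D'}$. Let $F$ and $\theta<1$ be given by Theorem~\ref{extension} for $D''$. Take
a weight that has compact support in $D''$ and is holomorphic in $z$ near $\overline{D'}$,
see, e.g., \cite[Section~5]{SK}. The corresponding Koppelman formula in ambient space reads
$v=\debar Kv+K\debar v+Pv$ in $D'$. Here $Pv$ is holomorphic, and it vanishes if $q\geq1$.
The kernel of $K$ is a sum of smooth forms times components of the Bochner--Martinelli
form, so $K\colon C^\theta(D'')\to C^{1,\theta}(D')$ is bounded by the Schauder estimates.

Put $\Proj=PF$ and $\K_0=i^*KF$. Since $F$ commutes with $\debar$,
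\[
\debar\K_0+\K_0\debar=1-i^*\Proj\quad\text{on }X'_{reg}.
\]
Take $\RR$ and $\A$ as in (S1) with $U=D'$, and let $\K$ be the resulting lift of
$\RR\K_0+\A$. It is continuous from $\E^{p,q}(X)$ to $C^{1,\theta/2}_{p,q-1}(D')$, and
$i^*\K\varphi$ is smooth. Finally, on $X'_{reg}$,
\[
\debar\K+\K\debar=\RR(1-\Proj)+1-\RR=1-\Proj,
\]
because $\RR$ fixes holomorphic $p$-forms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Let $\tilde\varphi\in\E^q$ represent $\varphi$. Then $\psi=\debar\tilde\varphi$ is in
$\N^{q+1}$. Let $\beta\in\E^q$ represent $\tau\psi$. By Proposition~\ref{key},
$\Lambda\psi+\debar\beta$ is $\debar$-closed and belongs to $\I^{q+1}$. By \eqref{exact} it
equals $\debar\beta'$ for some $\beta'\in\I^q$. The form
\[
v=\tilde\varphi-T\psi+\beta-\beta'
\]
is then locally H\"older continuous and $\debar$-closed in $D$, and $i^*v=\varphi$.

By H\"ormander's theorem, $\debar u_0=v$ has a solution in $L^2$ with respect to a suitable
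smooth weight. The solution of minimal norm is annihilated by the formal adjoint of
$\debar$, so it is $C^1$ by interior elliptic regularity. Apply (S2) with $U=D$ to $u_0$ and
$\tilde\varphi$. Then $\RR i^*u_0+\A\varphi$ is smooth and is the pullback of a $C^1$-form
$u$ in $D$. Moreover $\debar i^*u=\RR\varphi+\debar\A\varphi=\varphi$.
\end{proof}

\section{Optimality}\label{sharpsec}

\begin{proof}[Proof of Theorem~\ref{sharp}]
We use coordinates $(z,w)\in\C^n\times\C$. Choose an integer $b$ such that
$\gamma:=\min(b\theta,b-2)>2$. Put $g_0=z_1^b$ and $g_j=z_jg_0$ for $j=1,\ldots,q$. With
$m=3(q+1)$ and $l=(b+1)(m+1)+1$, let
\[
P=\prod_{j=0}^q(w^3-g_j^3),\qquad Q=z_1^l+\cdots+z_q^l,\qquad X=\{P=cQ\},
\]
where $c\in\C$ is arbitrary for the moment. Let
\[
\Phi=d\bar z_1\wedge\cdots\wedge d\bar z_q\wedge dz_1\wedge\cdots\wedge dz_p,
\qquad \varphi=\bar w\,\Phi .
\]
Since $X=X_0\times\C^{n-q}$ with $\dim X_0=q$, the form $\varphi$ is $\debar$-closed on $X$.
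Suppose that $u$ is $C^{1,\theta}$ near $0$ and that $\debar i^*u=i^*\varphi$.

Fix balls $V'\Subset V\subset\C^n$ such that $|z_1|,\ldots,|z_q|$ are non-zero and distinct
on $\overline V$. For $z\in rV$ and small $r$, the $m$ roots $\lambda g_j$ of $P$, where
$\lambda^3=1$, are at mutual distances $\gtrsim r^{b+1}$. On the circles of radius
$r^{2b+2}$ around them, $|P|\gtrsim r^{l-1}$ and $|Q|\lesssim r^l$. By Rouch\'e's theorem,
$X$ thus consists over $rV$ of $m$ disjoint holomorphic graphs
$s_{\lambda j}(z)=(z,\lambda g_j+O(r^{2b+2}))$. By Cauchy's estimates the error terms have
derivatives $O(r^{2b+1})$ on $rV'$, where we work from now on.

Write $u=a+dw\wedge a'+d\bar w\wedge a''+dw\wedge d\bar w\wedge a'''$, where $a,\ldots,a'''$
contain neither $dw$ nor $d\bar w$. Put $\alpha=(\partial a/\partial\bar w)(z,0)$ and
$\beta=a''(z,0)$. We have $|g_j|\lesssim r^b$ and $|dg_j|\lesssim r^{b-1}$. Expand $u$ at
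$w=0$ and use that $\sum\lambda=\sum\lambda^2=0$. For
$U_j=\frac13\sum_\lambda\lambda\,s_{\lambda j}^*u$ this gives
\[
U_j=\bar g_j\alpha+d\bar g_j\wedge\beta+O(r^{b+\gamma}),\qquad
\debar U_j=\bar g_j\Phi+O(r^{b+\gamma}),\qquad j=0,\ldots,q .
\]
Hence, for $j\geq1$,
\[
U_j-\bar z_jU_0=d\bar z_j\wedge\bar g_0\beta+e_j,\qquad e_j=O(r^{b+\gamma}).
\]
Applying $\debar$ we get
\[
d\bar z_j\wedge\big(U_0-\debar(\bar g_0\beta)\big)=-\debar e_j+O(r^{b+\gamma}).
\]
Now apply $\partial/\partial\bar z_j$, in the sense of distributions, and sum over
$j=1,\ldots,q$. Modulo $d\bar z_{q+1},\ldots,d\bar z_n$ the left-hand side becomes
$\debar U_0$. Comparing coefficients of $\Phi$, we find that on $rV'$ the function
$\bar z_1^b$ is a finite sum of derivatives, of order at most $2$, of functions that are
$O(r^{b+\gamma})$. Test this against $\chi(z/r)$, where $\chi\in C_c^\infty(V')$ and
$\int\bar z_1^b\chi\,dV\neq0$. We obtain $r^{b+2n}\lesssim r^{b+\gamma-2+2n}$, which is
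false for small $r$ since $\gamma>2$.

It remains to see that $X$ is normal for suitable $c$ if $q\geq2$. If $c$ is not one of the
finitely many critical values of $P/Q$, then the points of $X_0$ where $dP=c\,dQ$ lie in
$\{P=Q=0\}$. This set has pure dimension $q-1$ and is finite over $\{Q=0\}\subset\C^q$, so
$dQ\neq0$ generically on each of its components. On a given component, $dP=c\,dQ$ can
therefore hold identically for at most one $c$. For all but finitely many $c$, the singular
locus of the hypersurface $X$ thus has codimension at least $2$ in $X$, and then $X$ is
normal.
\end{proof}

\end{document}
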